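\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\qi}{q_{\mathrm{in}}}
\newcommand{\qf}{q_{\mathrm{fin}}}

\title{Measurable embeddability between right-angled Artin groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
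We prove that no algorithm decides, given two finite graphs $\Delta$ and $\Gamma$, whether the right-angled Artin group $A(\Delta)$ measurably embeds into $A(\Gamma)$. The set of pairs for which it does is not even recursively enumerable, and this already holds among groups of cohomological dimension $22$. The same is true for the existence of free probability measure-preserving actions with nested orbits, and for mutual measurable embeddability. In particular, the algorithmic classification obtained by Abgrall, Gurieva and Horbez for graphs without induced squares has no counterpart for arbitrary graphs.

The proof encodes Post's correspondence problem in a pair of graphs. A solution obstructs every measurable embedding, through an iterated recurrence argument. When there is no solution, an embedding is obtained from a random labelling of hyperplanes.
\end{abstract}

\setcounter{tocdepth}{1}
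\tableofcontents

\section{Introduction}

A simplicial graph $\Gamma$ determines a \textbf{right-angled Artin group} (RAAG) $A(\Gamma)$: it is generated by the vertices of $\Gamma$, subject to the commutation of the two endpoints of each edge. Much of the theory of these groups consists in translating relations between them into combinatorial conditions on their graphs. This paper shows that, for measurable embeddings, no effective translation exists.

On the algebraic side, Kim and Koberda \cite{KK} showed that when $\Gamma$ is triangle free, $A(\Delta)$ is a subgroup of $A(\Gamma)$ exactly when $\Delta$ is an induced subgraph of the \textbf{extension graph} $\Gamma^{\mathrm{ext}}$, the commutation graph of the conjugates of the vertices of $\Gamma$. Casals-Ruiz \cite{Cas} proved that this last condition is decidable. On the geometric side, quasi-isometric embeddings between RAAGs have been studied by Rull \cite{Rul} and by Bader, Bensaid and Petyt \cite{BBP}.

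In measured group theory, the corresponding notion is due to Sako \cite{Sak}. A countable group $H$ \textbf{measurably embeds} into a countable group $G$ if $G$ and $H$ have commuting, free, measure-preserving actions on a standard measure space, both with measurable fundamental domains, that of $G$ having finite positive measure. This relation is far more flexible than containment: for example, $F_2$ measurably embeds into every non-amenable group \cite{GL}.

Building on work of Horbez and Huang on measure equivalence \cite{HH}, Abgrall, Gurieva and Horbez \cite[Theorem~1.1]{AGH} recently classified the RAAGs that measurably embed into $A(\Gamma)$ when $\Gamma$ has no induced square. Their criterion is that $\Delta$, after identifying vertices with equal stars, be an induced subgraph of the clique graph of $\Gamma^{\mathrm{ext}}$. They deduce an algorithm, and leave open the case of graphs with squares. Our main result settles the general decision problem.

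\begin{thm}[Undecidability of measurable embeddings]\label{thm:main}
There is an algorithm which associates to every instance $\cP$ of Post's correspondence problem two finite graphs $\Delta,\Gamma$ of clique number $22$, such that the following are equivalent:
\begin{enumerate}
\item $A(\Delta)$ measurably embeds into $A(\Gamma)$;
\item $A(\Delta)$ and $A(\Gamma)$ have free measure-preserving actions on a standard probability space such that almost every $A(\Delta)$-orbit is contained in an $A(\Gamma)$-orbit;
\item $\cP$ has no solution.
\end{enumerate}
Consequently, the set of pairs of finite graphs satisfying (1) is not recursively enumerable, and neither is the set of pairs satisfying (2).
\end{thm}

This excludes every criterion which asks for a finite, checkable certificate. For instance, measurable embeddability cannot be characterised by the occurrence of a finite graph computed from $\Delta$ inside a computable graph built from $\Gamma$, whichever variant of the extension graph is used.

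\begin{cor}\label{cor:mutual}
No algorithm decides, given two finite graphs, whether each of the associated RAAGs measurably embeds into the other.
\end{cor}

\subsection*{A word on the proof of Theorem~\ref{thm:main}}

We first turn $\cP$ into a finite automaton which walks in a direct product of two free groups. This step is classical: such products have been a source of undecidability since Mihailova \cite{Mih}, and see \cite{AH,LS} for automata over partially commutative alphabets. The work lies in making measurable embeddings simulate the automaton.

\medskip
\emph{On the proof of (1)$\Rightarrow$(3), see Section~\ref{sec:obstruction}.} Each vertex $\ell$ of a subgraph $\Delta_0$ of $\Delta$ comes with a set $K_\ell$ of vertices of $\Gamma$. A rigid subgraph common to $\Delta$ and $\Gamma$ forces the cocycle of any measurable embedding to send $\ell$ into $A(K_\ell)$. Here we use the parabolic supports of \cite{HH}, as in \cite{AGH}, and a boundary argument going back to Adams \cite{Ada}.

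Most of the groups $A(K_\ell)$ have a cyclic direct factor $\gen{t_\ell}$, whose generator we call a test. Suppose that $\gamma$ does not commute with $\ell$, but that its image commutes with $t_\ell$. Recurrence and the non-amenability of $\gen{\ell,\gamma\ell\gamma^{-1}}$ then produce a new element whose image does not involve $t_\ell$, and which can be submitted to another test. The tests are arranged so that chains of such operations follow the paths of the automaton. A solution of $\cP$ leads to an element which contradicts the existence of the embedding. The last step is the obstruction from central subgroups used in \cite{Gur,AGH}; the iteration is what is new here.

\medskip
\emph{On the proof of (3)$\Rightarrow$(2), see Section~\ref{sec:construction}.} We send each generator to a product of commuting elements, as in \cite{KK}, but these now depend on a random label attached to each hyperplane. A first moment estimate limits how much of a word can cancel. Using this, we extract from any relation a nested sequence of cancelling tests, which spells out a solution of $\cP$.

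\paragraph{Organisation of the paper.} Section~\ref{sec:raags} contains background on RAAGs, and Section~\ref{sec:graphs} defines $\Delta$ and $\Gamma$. Section~\ref{sec:measured} collects the measured tools. The two main implications are proved in Sections~\ref{sec:obstruction} and~\ref{sec:construction}, and we conclude in Section~\ref{sec:conclusion}.

\section{Background on right-angled Artin groups}\label{sec:raags}

\subsection{Parabolic subgroups}

We identify sets of vertices with the subgraphs they induce. The \textbf{link} $\lk(y)$ is the set of neighbours of $y$, and $\st(y)=\lk(y)\cup\{y\}$. For a set $Y$ of vertices, $A(Y)$ is the subgroup it generates and $Y^\perp=\bigcap_{y\in Y}\lk(y)$. Erasing the generators outside $Y$ defines a retraction onto $A(Y)$. A conjugate of $A(Y)$ is a \textbf{parabolic subgroup} of \textbf{type} $Y$.

\begin{facts}\label{facts:raag}
Let $\Gamma$ be a finite graph.
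\begin{enumerate}
\item Types are well defined, and intersections of parabolic subgroups are parabolic. A parabolic subgroup contained in $A(Y)$ is conjugate within $A(Y)$ to some $A(Y')$ with $Y'\subseteq Y$. The normaliser of $A(Y)$ is $A(Y)\times A(Y^\perp)$, and the centraliser of a vertex $y$ is $A(\st(y))$. See \cite{DKR,AM}.
\item Two non-commuting elements of $A(\Gamma)$ freely generate a free group \cite{Bau}.
\item Finitely many pairwise commuting conjugates of vertices can be simultaneously conjugated to vertices \cite[Lemma~3.2]{AGH}. In particular, distinct conjugates of one vertex never commute.
\end{enumerate}
\end{facts}

\begin{lem}\label{lem:product}
Let $P,P'$ be parabolic subgroups of types $Y,Y'$, with $P'$ normalising $P$. Then $Y'\subseteq Y\cup Y^\perp$, and $PP'$ is parabolic of type $Y\cup Y'$. If $Y'\subseteq Y$, then $P'\subseteq P$.
\end{lem}

\begin{proof}
We may assume that $P=A(Y)$. By Facts~\ref{facts:raag}(1), $Y'\subseteq Y\cup Y^\perp$ and
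$P'=gA(Y'\cap Y)g^{-1}\times hA(Y'\setminus Y)h^{-1}$ with $g\in A(Y)$ and $h\in A(Y^\perp)$. Hence $PP'=hA(Y\cup Y')h^{-1}$.
\end{proof}

\subsection{Cancellation}

In this subsection the graph may be infinite. By a \textbf{letter} of a word we mean an occurrence of a generator or of its inverse. Subwords consist of consecutive letters. A word is \textbf{reduced} if it is a shortest representative of its element. A reduced word representing an element of $A(Y)$ only has letters from $Y$.

A word fails to be reduced exactly when it contains two letters $y^{\pm1},y^{\mp1}$ separated only by letters from $\lk(y)$, see \cite{HM}. Delete such pairs one after the other until the word is reduced. The resulting family of pairs of letters of the original word is a \textbf{cancellation pairing}, and the unpaired letters \textbf{survive}. The \textbf{gap} of a pair is the subword strictly between its two letters. Two pairs \textbf{cross} if exactly one letter of one lies in the gap of the other.

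\begin{lem}\label{lem:cancel}
Every cancellation pairing has the following properties.
\begin{itemize}
\item[(C1)] In the gap of a pair $y^{\pm1},y^{\mp1}$, every letter which is not from $\lk(y)$ is paired with another letter of this gap.
\item[(C2)] Deleting from a subword all pairs contained in it does not change the element it represents. In particular, the gap of a pair $y^{\pm1},y^{\mp1}$ represents an element of $A(\lk(y))$.
\end{itemize}
\end{lem}

\begin{proof}
A letter as in (C1) was deleted before the given pair, and neither letter of that pair can have separated it from its partner. By (C1), the pairs contained in a subword can be deleted from it in their original order, which gives (C2).
\end{proof}

\section{From correspondence problems to graphs}\label{sec:graphs}

\subsection{The automaton}

An instance $\cP$ of Post's correspondence problem is a list $(x_1,y_1),\dots,(x_k,y_k)$ of pairs of words over a finite alphabet $\mathsf A$. A \textbf{solution} is a non-empty sequence of indices with $x_{i_1}\cdots x_{i_r}=y_{i_1}\cdots y_{i_r}$. The existence of a solution is undecidable \cite{Post}. As solutions can be searched for, the set of instances without one is not recursively enumerable.

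Let $\Theta$ be the complete bipartite graph with parts $\mathsf A\sqcup\{\#\}$ and $\{1,\dots,k\}\sqcup\{\natural\}$. For a word $x$ over $\mathsf A$, let $\hat x$ be obtained by inserting $\#$ after each letter. Put $X_i=i\,\natural\,\hat x_i$ and $Y_i=i\,\natural\,\hat y_i$. The words
\begin{equation}\label{eq:language}
X_{i_1}\cdots X_{i_r}\cdot\overline{Y_{j_1}\cdots Y_{j_s}}\qquad(r,s\geq1),
\end{equation}
where the bar reverses the order of the letters, form a regular language without the empty word. We can therefore compute a non-deterministic finite automaton of the following form. It has a set $Q$ of states and a set $E$ of transitions. A transition $e$ goes from $e^-\in Q$ to $e^+\in Q$ and reads a letter $u_e\in\Theta$. There are two distinct states $\qi,\qf$, and no transition leaves $\qf$. The paths from $\qi$ to $\qf$, called \textbf{accepting}, read exactly the words \eqref{eq:language}.

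\begin{lem}\label{lem:post}
\begin{enumerate}
\item If $\cP$ has a solution, there are an accepting path $e_1,\dots,e_N$ and signs $\epsilon_i$ such that $u_{e_1}^{\epsilon_1}\cdots u_{e_N}^{\epsilon_N}=1$ in $A(\Theta)$.
\item Let $e_1,\dots,e_N$ be an accepting path. If $\nu_1\cdots\nu_N=1$ in some graph product over $\Theta$, where each $\nu_i$ is a non-trivial element of the vertex group of $u_{e_i}$, then $\cP$ has a solution.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), use the solution for both sequences of indices in \eqref{eq:language}, with sign $+1$ on the first half and $-1$ on the second. For (2), the graph product is a direct product of two free products. The projection of either half of \eqref{eq:language} to either part of $\Theta$ has no two equal consecutive letters, so it gives a normal form in the corresponding free product. The projections of the two halves are thus mirror images of each other. This says that $(i_1,\dots,i_r)=(j_1,\dots,j_s)$ and that this sequence is a solution.
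\end{proof}

\subsection{The graphs $\Delta_0$ and $\Gamma_0$}

The graph $\Delta_0$ has vertex set
\[V=B\sqcup Q\sqcup E,\qquad\text{where}\quad B=\Theta\sqcup\{a_e,b_e,v_e\mid e\in E\}.\]
Its edges are those of $\Theta$ and, for each $e\in E$, the triangle on $a_e,b_e,v_e$ and the edge $v_eu_e$. The vertices in $Q\sqcup E$ are called \textbf{isolated}. Links and stars of vertices of $V$ are taken in $\Delta_0$ unless otherwise stated, so $\st(v_e)=\{v_e,a_e,b_e,u_e\}$.

Next we define an auxiliary graph $\Lambda$. Set
\begin{gather*}
D_1=V,\qquad D_2=D_5=D_7=\Theta,\qquad D_3=B\cup E,\qquad D_4=B\cup Q,\\
D_6=\Theta\cup\{a_e,b_e\mid e\in E\},\qquad D_8=Q\cup\{v_e\mid e\in E\}.
\end{gather*}
For $1\leq i\leq8$, the graph $\Lambda$ has a vertex $\ell^{(i)}$ for each $\ell\in D_i$; these vertices form \textbf{track} $i$. It also has a vertex $t_\ell$, called a \textbf{test}, for each $\ell\in V\setminus(\Theta\cup\{\qf\})$. We say that $\ell^{(i)}$ and $t_\ell$ lie \textbf{over} $\ell$. Two distinct vertices of $\Lambda$ are adjacent \emph{except} in the following cases.
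\begin{itemize}
\item They are on the same track or are both tests, and lie over non-adjacent vertices.
\item They form one of the following pairs, with $u\in\Theta$, $e\in E$ and $q\in Q$ arbitrary:
\[\{u^{(2)},\qf^{(1)}\},\qquad\{u^{(5)},b_e^{(4)}\},\qquad\{u^{(7)},a_e^{(6)}\},\qquad\{u^{(7)},q^{(8)}\}.\]
\item One is a test and the other is $\ell^{(i)}$, with $\ell$ in the corresponding entry of Table~\ref{tab:tests}.
\end{itemize}

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c|c}
 & track $3$ & track $4$ & track $5$ & track $8$\\ \hline
$t_{a_e},\ t_{b_e}$ & $E$ & $Q$ & $\varnothing$ & $\varnothing$\\
$t_{v_e}$ & $D_3\setminus\st(v_e)$ & $\varnothing$ & $\varnothing$ & $Q$\\
$t_e$ & $D_3\setminus\{e,v_e\}$ & $D_4\setminus(\st(v_e)\cup\{e^+\})$ & $\Theta$ & $Q$\\
$t_q$ & $D_3\setminus\{e,v_e\mid e^-=q\}$ & $D_4\setminus\{q\}$ & $\varnothing$ & $\varnothing$
\end{tabular}
\caption{The track vertices which do \emph{not} commute with a given test.}\label{tab:tests}
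\end{table}

By inspection, distinct vertices of $\Lambda$ lying over equal or adjacent vertices of $\Delta_0$ are adjacent.

Let $\Gamma_0$ be obtained from $\Lambda$ by replacing every track vertex with two non-adjacent copies of itself. Thus $A(\Gamma_0)$ is the graph product over $\Lambda$ with vertex groups $F_2$ on the tracks and $\ZZ$ at the tests. We use the same terminology in $\Gamma_0$ as in $\Lambda$. Let $K_\ell$ be the set of vertices over $\ell$, and let $Z$ consist of track $1$ together with (the copies of) $\qi^{(4)}$ and $\qi^{(8)}$.

\subsection{The graphs $\Delta$ and $\Gamma$}

Let $d=22$, $m=|V|$ and $n=20dm^2+1$. Let $\Sigma$ be the graph with vertices $z_i$, for $i\in\ZZ/n\ZZ$, in which distinct vertices are adjacent when their indices are at cyclic distance at most $d-1$. Fix a bijection $j\colon V\to\{1,\dots,m\}$ and put
\[\alpha_\ell=6dm\,j(\ell),\qquad\beta_\ell=\alpha_\ell+3d\,j(\ell).\]
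The numbers $0,\alpha_\ell,\beta_\ell$ are distinct multiples of $3d$ in $[0,n/2)$.
\begin{itemize}
\item The graph $\Delta$ is obtained from $\Delta_0\sqcup\Sigma$ by joining each $\ell\in V$ to $z_{\alpha_\ell}$ and $z_{\beta_\ell}$.
\item The graph $\Gamma$ is obtained from $\Gamma_0\sqcup\Sigma$ by joining every vertex of $K_\ell$ to $z_{\alpha_\ell}$ and $z_{\beta_\ell}$, for each $\ell\in V$, and every vertex of $Z$ to $z_0$.
\end{itemize}

\begin{lem}\label{lem:cliques}
Both graphs have clique number $d$, and their $d$-cliques are the sets $C_i=\{z_i,\dots,z_{i+d-1}\}$.
\end{lem}

\begin{proof}
The graph $\Delta_0$ has clique number $3$. A clique of $\Gamma_0$ has at most three tests, at most three vertices on each of the tracks $1,3,4$, at most two on each of the tracks $2,5,6,7$, and at most one on track $8$. So it has at most $21$ vertices. A clique of $\Gamma$ meeting both $\Gamma_0$ and $\Sigma$ consists of one vertex of $\Sigma$ and a clique in $Z$ or in some $K_\ell$, so it has at most $10$ vertices. A clique of $\Delta$ meeting both $\Delta_0$ and $\Sigma$ is an edge.
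\end{proof}

\section{Background on measurable embeddings}\label{sec:measured}

All sets and maps are measurable, and we neglect null sets. Subsets denoted by $U$ or $U'$ have positive measure.

\subsection{Cocycles}

Let $H,G$ be countably infinite groups, with $H$ acting on the right on a standard probability space $X$ and preserving the measure. A \textbf{cocycle} is a map $c\colon X\times H\to G$ with $c(x,hh')=c(x,h)c(xh,h')$. It has \textbf{trivial kernel on $U$} if the conditions $x,xh\in U$ and $c(x,h)=1$ imply $h=1$. It is \textbf{proper} if $X$ is a countable union of such sets $U$. Properness is preserved when $c$ is replaced by a \textbf{cohomologous} cocycle $g(x)^{-1}c(x,h)g(xh)$, as one sees by restricting to the level sets of $g\colon X\to G$.

\begin{lem}\label{lem:cocycles}
\begin{enumerate}
\item If $H$ measurably embeds into $G$, there is a proper cocycle $X\times H\to G$ over a free action.
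\item If some cocycle $c\colon X\times H\to G$ has trivial kernel on $X$, then $H$ measurably embeds into $G$.
\item If moreover $X$ is atomless and $c$ takes values in a subgroup $G_1$ of infinite index, then $G$ and $H$ have free measure-preserving actions on a standard probability space such that each $H$-orbit lies in a $G$-orbit.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write the commuting actions as $g\omega$ and $\omega\cdot h$, with fundamental domains $X$ for $G$ and $D$ for $H$. The formula $x\cdot h=c(x,h)(xh)$ defines an action of $H$ on $X$ and a cocycle, which has trivial kernel on each set $X\cap D\cdot h$. To make the action free, take its product with a Bernoulli shift.

(2) Let $G$ act on $\Omega=G\times X$ by left multiplication, and $H$ by $(g,x)\cdot h=(gc(x,h),xh)$. This $H$-action is free and each orbit meets each set $\{g\}\times X$ at most once. An enumeration of $G$ therefore provides a fundamental domain.

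(3) The group $G$ acts on the $\sigma$-finite measure space $Y=\Omega/H$. We view $X$ as the subset $\{1\}\times X$ of $Y$, so that $xh=c(x,h)^{-1}x$. There is an equivariant map $Y\to G/G_1$, so $Y$ has no invariant subset of finite positive measure. Hence the action of $G$ on the Poisson point process on $Y$ is ergodic. Indeed, by the Fock space decomposition \cite[Chapter~18]{LP}, a non-constant invariant $L^2$ function would give a non-zero invariant $F\in L^2(Y^k)$ with $k\geq1$, and a marginal of $|F|^2$ would be invariant and integrable on $Y$.

Let $M$ be the product of this process with a Bernoulli shift, a free ergodic $G$-space. Let $\widetilde M$ be the set of pairs $(\omega,x)$, where $\omega\in M$ and $x\in X$ is a point of the configuration of $\omega$. Give it the measure obtained by integrating counting measure on the fibres over $M$. Its total mass is the expected number of points in $X$, which is $1$. The formula $(\omega,x)h=(c(x,h)^{-1}\omega,xh)$ defines a free measure-preserving action of $H$ on $\widetilde M$. Cut $\widetilde M$ into countably many pieces projecting injectively to $M$. By ergodicity, their projections can be moved within $G$-orbits so as to partition $M$. This identifies $\widetilde M$ with $M$ and gives the required actions.
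\end{proof}

\subsection{Recurrence}

For the rest of this section, $H=A(\Delta)$ and $G=A(\Gamma)$, and $c$ is a proper cocycle over a free action. We also write $c(x,xh)$ for $c(x,h)$. For subgroups $H'\leq H$ and $G'\leq G$, consider the equivalence relation
\[\cR_U(H',G')=\{(x,xh)\in U\times U\mid h\in H',\ c(x,h)\in G'\}.\]
We call $(H',G')$ \textbf{recurrent on $U$} if almost all its classes are infinite. The first of the following rules is Poincar\'e recurrence, and the second follows from the cocycle identity.
\begin{itemize}
\item[(R1)] A pair which is recurrent on $U$ is recurrent on every $U'\subseteq U$.
\item[(R2)] If $c(x,\gamma)=g$ for all $x\in U$ and $(H',G')$ is recurrent on $U\gamma$, then $(\gamma H'\gamma^{-1},gG'g^{-1})$ is recurrent on $U$.
\end{itemize}

We use two standard facts about amenable equivalence relations, for which our general reference is \cite{CFW}. An increasing union of finite relations is amenable. A relation is amenable if it has a cocycle to a countable abelian group with amenable kernel. For the second fact, the skew product is amenable because its restriction to each level is, and one averages its invariant means over the abelian group (compare \cite[Section~4]{RW}).

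\begin{lem}\label{lem:commutator}
Let $h_1,h_2\in H$ be non-commuting, and let $(\gen{h_1},G')$ and $(\gen{h_2},G')$ be recurrent on $U$. Then $\cR_U(\gen{h_1,h_2},G')$ is not amenable, and $(\gen{h_1,h_2},[G',G'])$ is recurrent on $U$.
\end{lem}

\begin{proof}
The two relations $\cR_U(\gen{h_i},G')$ are hyperfinite with infinite classes. By Facts~\ref{facts:raag}(2) they generate their free product, which has normalised cost $2$ and is therefore not amenable \cite{Gab}. The same holds on every $U'\subseteq U$. So the kernel of the induced cocycle to $G'/[G',G']$ cannot have finite classes on a set of positive measure.
\end{proof}

\subsection{Parabolic supports}

The next lemma is a form of \cite[Lemmas~3.7 and~3.8]{HH}, and we include its short proof. In this lemma and in Lemma~\ref{lem:private}, stars are taken in $\Delta$. Put $\cR_U(\ell)=\cR_U(\gen\ell,G)$.

\begin{lem}\label{lem:support}
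For each vertex $\ell$ of $\Delta$ there is a map $P_\ell$ from $X$ to the set of non-trivial parabolic subgroups of $G$, such that the following hold.
\begin{itemize}
\item[(S1)] $X$ is a countable union of sets $U$ on which $P_\ell$ is constant and contains $c(\cR_U(\ell))$.
\item[(S2)] If a parabolic subgroup contains $c(\cR_U(\ell))$, then it contains $P_\ell(x)$ for $x\in U$.
\item[(S3)] If $h\in A(\st(\ell))$, then $P_\ell(x)=c(x,h)P_\ell(xh)c(x,h)^{-1}$.
\item[(S4)] If $\ell,\ell'$ are adjacent, then $P_{\ell'}(x)$ normalises $P_\ell(x)$.
\end{itemize}
\end{lem}

\begin{proof}
Inside any set of positive measure, choose a subset $U$ and a parabolic subgroup containing $c(\cR_U(\ell))$, with type of least possible size. Since parabolic subgroups are closed under intersection, an exhaustion argument gives (S1) and (S2). Properness and (R1) show that $P_\ell(x)\neq1$.

For (S3), restrict to a set $U$ on which $c(\cdot,h)$ is a constant $g$, and such that $Uh$ is as in (S1). Since $h$ commutes with $\ell$, we have $c(\cR_U(\ell))=g\,c(\cR_{Uh}(\ell))g^{-1}$. So (S2) gives one inclusion, and $h^{-1}$ gives the other. For (S4), if $P_\ell$ is constant on $U$, then (S3) shows that $c(\cR_U(\ell'))$ lies in its normaliser. This normaliser is parabolic, so (S2) applies.
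\end{proof}

We write $W_\ell(x)$ for the type of $P_\ell(x)$. By (S4) and Lemma~\ref{lem:product},
\begin{equation}\label{eq:types}
W_{\ell'}(x)\subseteq W_\ell(x)\cup W_\ell(x)^\perp\qquad\text{whenever $\ell,\ell'$ are adjacent.}
\end{equation}

\section{From solutions to obstructions}\label{sec:obstruction}

This section proves the following proposition, which gives (1)$\Rightarrow$(3) in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:obstruction}
If $\cP$ has a solution, then $A(\Delta)$ does not measurably embed into $A(\Gamma)$.
\end{prop}

Throughout the section, $c\colon X\times A(\Delta)\to A(\Gamma)$ is a proper cocycle over a free action.

\subsection{Rigidity of supports}

\begin{lem}\label{lem:private}
Let $\ell,\ell'$ be distinct non-adjacent vertices of $\Delta$, and let $C$ be a clique of common neighbours of $\ell$ and $\ell'$. Then $W_\ell(x)\not\subseteq\bigcup_{k\in C}W_k(x)$ for almost every $x$.
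\end{lem}

\begin{proof}
Suppose the inclusion holds on $U$. Shrink $U$ so that $c$ has trivial kernel on it, and so that it is as in (S1) for $\ell$ and all $k\in C$. By (S4) and Lemma~\ref{lem:product}, the subgroups $P_k$ generate a parabolic subgroup $M$ of type $W=\bigcup_{k\in C}W_k$, and $M$ contains $P_\ell$. Choose a non-trivial power $\gamma$ of $\ell'$ and $U'\subseteq U$ such that $U'\gamma\subseteq U$ and $c(\cdot,\gamma)$ is constant on $U'$. By (S3), this constant normalises $M$. By (R1), (R2) and Lemma~\ref{lem:commutator}, the relation
\[\cS=\cR_{U'}(\gen{\ell,\gamma\ell\gamma^{-1}},M)\]
is not amenable. We reach a contradiction by showing that it is.

\textbf{Step 1: Invariant ends.} For $y\in W$, let $T_y$ be the Bass--Serre tree of $A(\Gamma)$ as an HNN extension of $A(\Gamma\setminus\{y\})$ over $A(\lk(y))$. Its vertices and ends form a compact metrisable space, for the topology generated by half-trees. Pick $k\in C$ with $y\in W_k$. We work on the set of $x\in X$ with $y\in W_k(x)$, which is $A(\st(k))$-invariant by (S3). As $\gen k$ is amenable, there is a family of probability measures on the compactified tree with $\eta_x=c(x,k)\eta_{xk}$, see \cite{Zim}.

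Any such $\eta_x$ is carried by at most two ends. Otherwise, either $\eta_x$ charges the vertices, or the medians of triples of distinct ends give a non-zero finite measure on the vertices. The vertices of maximal mass form an equivariant finite set. On a set $U''$ of positive measure where this finite set is constant, $c(\cR_{U''}(k))$ fixes a vertex. It then lies in a conjugate of $A(\Gamma\setminus\{y\})$, contradicting (S2).

Equivariant families are stable under countable convex combinations. So there is one whose set of atoms $\mathsf E_y(x)$ contains that of every other, almost everywhere. If $h\in A(\st(k))$, then $x\mapsto c(x,h)\eta_{xh}$ is again equivariant, so $\mathsf E_y(x)=c(x,h)\mathsf E_y(xh)$. In particular, $\mathsf E_y$ is equivariant under $\cS$.

\textbf{Step 2: Amenability.} Choose $\xi_y(x)\in\mathsf E_y(x)$. The subrelation of $\cS$ under which all the $\xi_y$ are equivariant is the kernel of a cocycle to $(\ZZ/2\ZZ)^W$. Let $o_y^r(x)$ be the $r$-th vertex of the ray from a base vertex of $T_y$ to $\xi_y(x)$. On this subrelation, the equations
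\[c(x,x')\,o_y^r(x')=o_y^{r+\delta_y(x,x')}(x)\qquad(r\text{ large})\]
define a cocycle $\delta$ to $\ZZ^W$. Its kernel is the increasing union of the subrelations $\cS_r$ on which $c(x,x')o_y^r(x')=o_y^r(x)$ for all $y\in W$.

On a set where all the maps $o_y^r$ are constant, the cocycle $c$ sends $\cS_r$ into the intersection of $M$ with one parabolic subgroup of type $\Gamma\setminus\{y\}$ for each $y\in W$. This intersection is trivial, so $\cS_r$ is trivial on that set. Countably many such sets cover $U'$, and the measure is finite and invariant, so $\cS_r$ has finite classes. Hence $\cS$ is amenable.
\end{proof}

\begin{lem}\label{lem:rigid}
The cocycle $c$ is cohomologous to one for which $c(x,z_0)\in\gen{z_0}$ and $c(x,\ell)\in A(K_\ell)$, for all $\ell\in V$ and almost every $x$.
\end{lem}

\begin{proof}
Fix $x$ outside a null set, and write $W_i=W_{z_i}(x)$.

\textbf{Step 1: A symmetry of $\Sigma$.} By Lemma~\ref{lem:private} with $\ell=z_i$ and $\ell'=z_{i+d}$, we can choose
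\[\phi(z_i)\in W_i\setminus(W_{i+1}\cup\dots\cup W_{i+d-1}).\]
By \eqref{eq:types}, the vertex $\phi(z_i)$ is adjacent to $\phi(z_{i+1}),\dots,\phi(z_{i+d-1})$. So $\phi\colon\Sigma\to\Gamma$ sends edges to edges, and Lemma~\ref{lem:cliques} gives $\phi(C_i)=C_{\psi(i)}$ for some $\psi(i)$. Consecutive cliques share $d-1$ vertices, so the increments of $\psi$ lie in $\{-1,0,1\}$. Their sum is $0$ or $\pm n$.

If it were $0$, then $\phi(\Sigma)$ would lie in an arc of at most $n/2+d$ consecutive vertices, and $\Sigma$ would be $d$-colourable. But a proper $d$-colouring gives $z_i$ and $z_{i+d}$ the same colour, which is absurd as $n$ and $d$ are coprime. So the increments are all $1$ or all $-1$. Since $\phi(z_i)$ is the only vertex of $C_{\psi(i)}\cap C_{\psi(i-d+1)}$, the map $\phi$ is induced by a rotation or reflection of $\ZZ/n\ZZ$.

\textbf{Step 2: $W_i=\{z_i\}$.} By \eqref{eq:types} and the choice of $\phi$, every vertex of $W_i$ is adjacent to $\phi(z_{i-d+1}),\dots,\phi(z_{i-1})$. Hence $W_i\subseteq\{\phi(z_{i-d}),\phi(z_i)\}$. It follows that $\phi(z_{i-d})$ belongs to neither $W_{i+1}$ nor $W_{i+1}^\perp$, so $W_i=\{\phi(z_i)\}$.

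For $\ell\in V$, the non-empty set $W_\ell(x)$ lies in the stars of both $\phi(z_{\alpha_\ell})$ and $\phi(z_{\beta_\ell})$. These two vertices thus have a common neighbour in $\Gamma_0$, so their indices belong to some set $\{0,\alpha_{\ell'},\beta_{\ell'}\}$. Comparing distances shows that $\phi$ preserves $\{z_{\alpha_\ell},z_{\beta_\ell}\}$. The only non-trivial symmetry doing so is $i\mapsto\alpha_\ell+\beta_\ell-i$, and it is different for different $\ell$. So $\phi$ is the identity.

\textbf{Step 3: A common conjugator.} Each $P_{z_i}(x)$ is generated by a conjugate $p_i$ of $z_i$. By (S4) and Facts~\ref{facts:raag}(3), there are elements $g_i$ with $p_k=g_iz_kg_i^{-1}$ for all $z_k\in C_i$. The element $h_i=g_i^{-1}g_{i+1}$ centralises $C_i\cap C_{i+1}$, so
\[h_i\in A(C_i\cap C_{i+1})\times\gen{z_i,z_{i+d}}.\]
Retract the cyclic relation $h_{i-d}h_{i-d+1}\cdots h_{i-d+n-1}=1$ onto $\gen{z_i,z_{i+d}}$. The factors before $h_i$ map into $\gen{z_i}$, and those after it into $\gen{z_{i+d}}$. So the second coordinate of $h_i$ has the form $z_i^rz_{i+d}^s$.

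For fixed $k$, the exponent sum of $z_k$ in $g_i$ is the same for all $i$ with $z_k\notin C_i$, because these $i$ form an arc. After multiplying each $g_i$ on the right by an element of $A(C_i)$, it is the same for all $i$. Then all exponent sums of $h_i$ vanish, so $h_i=1$. Let $g(x)$ be the common value of the $g_i$.

Replacing $c$ with $g(x)^{-1}c(x,h)g(xh)$, we get $P_{z_i}(x)=\gen{z_i}$ for all $i$ and almost every $x$. By (S3), $c(x,\ell)$ normalises $\gen{z_{\alpha_\ell}}$ and $\gen{z_{\beta_\ell}}$, so it lies in $A(K_\ell)$. Likewise, $c(x,z_0)$ normalises $\gen{z_{d-1}}$ and $\gen{z_{1-d}}$, so it lies in $\gen{z_0}$.
\end{proof}

\subsection{Running the automaton}

\begin{proof}[Proof of Proposition~\ref{prop:obstruction}]
Assume there is a measurable embedding. By Lemma~\ref{lem:cocycles}, there is a proper cocycle $c$ as in Lemma~\ref{lem:rigid}. Take a path $e_1,\dots,e_N$ and signs as in Lemma~\ref{lem:post}(1), with successive states $q_0=\qi,q_1,\dots,q_N=\qf$. Put $\tau_i=u_{e_1}^{\epsilon_1}\cdots u_{e_i}^{\epsilon_i}$, and choose $U$ on which each $c(\cdot,\tau_i)$ is a constant $\theta_i$. Then
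\[\theta_0=\theta_N=1,\qquad\theta_{i-1}^{-1}\theta_i\in A(K_{u_{e_i}}).\]
By (R1) and (R2), the following pairs are recurrent on $U$:
\begin{equation}\label{eq:pairs}
\big(\gen{\tau_i\ell\tau_i^{-1}},\ \theta_iA(K_\ell)\theta_i^{-1}\big),\qquad\ell\in V,\quad0\leq i\leq N.
\end{equation}

Say that $(\gamma,g)$ \textbf{occurs} if $\gamma\neq1$ and there is a positive measure set of $x\in U$ with $x\gamma\in U$ and $c(x,\gamma)=g$. Suppose that $(\gamma,g)$ occurs and that $(H',G')$ is recurrent on $U$. Rules (R1), (R2) and Lemma~\ref{lem:commutator} give two ways of finding another occurring pair $(\gamma',g')$.
\begin{itemize}
\item[(A)] We can take $\gamma'\in\gamma H'\gamma^{-1}$ and $g'\in gG'g^{-1}$.
\item[(B)] If $H'$ is generated by a conjugate of a vertex and does not commute with $\gamma$, we can take $\gamma'\in\gen{H',\gamma H'\gamma^{-1}}$, and $g'$ in the commutator subgroup of $\gen{G',gG'g^{-1}}$.
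\end{itemize}

Tracks $1$ and $2$ generate a direct factor of $A(\Gamma_0)$. We will only use the pairs \eqref{eq:pairs} with $\ell\notin\Theta$, and use $\ell=\qf$ only for $i=N$. Now track $2$ commutes with $\ell^{(1)}$ for $\ell\neq\qf$, and $\theta_N=1$. So every element $g$ that we construct has its component in this factor inside the subgroup generated by track $1$. We omit this component from now on.

Write $[\ell_1,\dots,\ell_r]_i$ for the subgroup generated by the vertices of track $i$ over $\ell_1,\dots,\ell_r$. We prove the following by descending induction on $i$.
\begin{itemize}
\item[$(\star)_i$] Some pair $(\gamma,g)$ occurs with $\gamma$ in the normal closure of $q_i$ in $A(\Delta_0)$, and with $g\in\theta_i([q_i]_4\times[q_i]_8)\theta_i^{-1}$.
\end{itemize}
For $i=N$ this follows from \eqref{eq:pairs}, because there is no test over $\qf$. Let $(\gamma,g)$ satisfy $(\star)_i$ with $i\geq1$. Write $e=e_i$, $p=q_{i-1}$, $q=q_i$, and $a,b,v,u$ for $a_e,b_e,v_e,u_e$. We perform five steps.
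\begin{enumerate}
\item Apply Lemma~\ref{lem:commutator} to the pairs \eqref{eq:pairs} for $(a,i)$ and $(b,i-1)$, with $G'$ generated by their second entries. This is allowed because $u^{\pm1}au^{\mp1}$ does not commute with $b$. We get a pair $(H',[G',G'])$ recurrent on $U$, with $H'\leq A(B)$.
\item Apply (A) to $(\gamma,g)$ and this pair.
\item Apply (B) to the result, with the pair \eqref{eq:pairs} for $(v,i-1)$.
\item Apply (B) to the result, with the pair for $(e,i-1)$.
\item Apply (B) to the result, with the pair for $(p,i-1)$.
\end{enumerate}
We check the non-commutation required by (B). The subgroup $A(B)$ is a free factor of $A(\Delta_0)$, hence malnormal, and $\gamma\notin A(B)$. So the element of $A(\Delta_0)$ produced in step~2 lies outside $A(B)$, and does not commute with $\tau_{i-1}v\tau_{i-1}^{-1}$. Steps~3 and~4 produce non-trivial elements of the normal closures of $v$ and $e$ respectively. These commute with no conjugate of $e$, respectively of $p$, because an isolated vertex generates its own centraliser in $A(\Delta_0)$.

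We now follow the images in $A(\Gamma_0)$, all conjugated by $\theta_{i-1}^{-1}$. Let $\kappa=\theta_{i-1}^{-1}\theta_i\in A(K_u)$, and let $\kappa_7$ be its component on track $7$. The groups from \eqref{eq:pairs} become $\kappa A(K_a)\kappa^{-1}$ and $A(K_b),A(K_v),A(K_e),A(K_p)$. The three sets of tracks $\{3\}$, $\{4,5\}$, $\{6,7,8\}$ commute with one another. We claim that at each stage the image lies in the product of the three groups in the corresponding row below. In particular, it involves no test.
\[\begin{array}{c|c|c|c}
 &\text{track }3&\text{tracks }4,5&\text{tracks }6,7,8\\ \hline
g&1&[q,u]_4&\kappa_7[q]_8\kappa_7^{-1}\\
\text{step }1&[a,b,u]_3&[a,b,u]_4&\kappa_7[a,b,u]_6\kappa_7^{-1}\\
\text{step }2&[a,b,u]_3&[q,a,b,u]_4&\kappa_7[a,b,u]_6\kappa_7^{-1}\\
\text{step }3&[v]_3&[v,q,a,b,u]_4&[v]_8\\
\text{step }4&[e,v]_3&1&1\\
\text{step }5&1&[p]_4&[p]_8
\end{array}\]
The first two rows use that track $5$ commutes with $[q,a,u]_4$ and track $7$ commutes with $[b,u]_6$. The tests $t_a,t_b$ commute with all vertices over $a,b,u$, so they disappear from the commutator subgroup in step~1. Step~2 uses that tracks $6$ and $8$ commute.

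By Table~\ref{tab:tests}, the rows of steps~2, 3 and~4 commute with $t_v$, $t_e$ and $t_p$ respectively. So in each of steps~3, 4 and~5 the relevant test splits off as a direct factor, and disappears from the commutator subgroup. The entries for step~3 follow because $[v]_3$ commutes with $[a,b,u]_3$, and $[v]_8$ with tracks $6$ and $7$. Those for steps~4 and~5 follow because, among tracks $3$ to $8$, the vertex $e$ only appears on track $3$, and $p$ only on tracks $4$ and $8$. The last row is $(\star)_{i-1}$.

Restoring the omitted component, $(\star)_0$ gives an occurring pair with $1\neq\gamma\in A(\Delta_0)$ and $g\in A(Z)$. Thus $g$ commutes with $z_0$, while $\gamma$ does not. By (R1), (R2) and Lemma~\ref{lem:commutator} with $G'=\gen{z_0}$, the pair $(\gen{z_0,\gamma z_0\gamma^{-1}},\{1\})$ is recurrent on a set of positive measure. By (R1), this contradicts properness.
\end{proof}

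\section{From unsolvable instances to measurable embeddings}\label{sec:construction}

We now turn to the converse.

\begin{prop}\label{prop:construction}
If $\cP$ has no solution, there is a cocycle $X\times A(\Delta)\to A(\Gamma)$ with trivial kernel on $X$, where $X$ is atomless.
\end{prop}

\subsection{Random labellings}

Let $\bH$ be the RAAG with generators $(\ell,k)\in V\times\mathbb N$, where $(\ell,k)$ and $(\ell',k')$ are adjacent when $\ell,\ell'$ are adjacent in $\Delta_0$. A letter $(\ell,k)^{\pm1}$ is an \textbf{$\ell$-letter} with \textbf{label} $k$. It is a $D$-letter if $\ell\in D$, and is isolated if $\ell$ is. For $D\subseteq V$, let $\bH_D$ be the subgroup generated by the $D$-letters. Let $\pi_D$ erase all other letters, both in words and in elements, and put $\pi_i=\pi_{D_i}$.

A \textbf{matching} of a word is a family of disjoint pairs of mutually inverse letters such that, for each $\ell$, no two pairs of $\ell$-letters cross. Note that mutually inverse letters have equal labels. By (C1), a cancellation pairing of $\pi_D(g)$ is a matching of $g$.

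The \textbf{hyperplanes} of the Cayley graph of $A(\Delta_0)$ are the classes of edges obtained by identifying opposite sides of commutation squares. A reduced path meets each hyperplane at most once. An edge corresponding to an isolated vertex is a hyperplane by itself, and we call it an isolated edge. If the hyperplanes are labelled by $\mathbb N$, then every path spells a word in the generators of $\bH$. Words spelled by reduced paths are called \textbf{admissible}. They are reduced, and their subwords are admissible.

\begin{lem}\label{lem:random}
There is an $A(\Delta_0)$-invariant random labelling of the hyperplanes which almost surely has the following property. If an admissible word contains two mutually inverse isolated letters, then any three matchings together cover less than half of its letters.
\end{lem}

\begin{proof}
Let $\epsilon=1/(12m)$, and let $L>(6m)^{12m}$ be an integer. Give the hyperplanes independent uniform colours in $\{1,\dots,L\}$. Call a reduced path of length $r$ \textbf{dense} if it has at least $\epsilon r$ disjoint, pairwise non-crossing pairs of edges, with the two edges of each pair having the same colour. There are at most $3^r$ non-crossing families of pairs, so a given path is dense with probability at most $3^rL^{-\epsilon r}$. The expected number of dense paths through a given edge is thus at most
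\[\sum_{r\geq1}2r(2m)^r3^rL^{-\epsilon r}<\infty.\]
So almost surely each edge shares a dense path with only finitely many other edges.

Independently give each isolated edge a uniform infinite binary sequence. Its \textbf{tag} is the shortest prefix distinguishing this sequence from those of all other isolated edges with which it shares a dense path. Distinct isolated edges of a dense path then have distinct tags. Label each hyperplane by its colour together with its tag, if it has one, and identify the countable set of possible labels with $\mathbb N$.

Suppose that three matchings cover at least half of an admissible word of length $r$. Then one of them has at least $\epsilon r$ pairs of $\ell$-letters for some $\ell$. So the path is dense, and its isolated letters have distinct labels.
\end{proof}

From now on, admissibility refers to a labelling with this property.

A \textbf{block} of a word is a maximal subword without isolated letters. It is \textbf{balanced} if, for each $e$, the exponents of its $a_e$-letters sum to zero, and so do those of its $b_e$-letters. A pair of mutually inverse isolated letters with gap $g'$ is \textbf{negligible} if
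\begin{itemize}
\item either $\pi_B(g')=1$,
\item or all blocks of $g'$ are balanced and $\pi_B(g')\in\bH_{\{a_e,b_e\}}$ for some $e$.
\end{itemize}
By (C2), the pairs of isolated letters in a cancellation pairing of $\pi_3(g)$ or $\pi_4(g)$ are negligible in $g$. By (C1), no two such pairs from the same pairing cross.

\begin{lem}\label{lem:cover}
Let $g$ be an admissible word. Suppose that its $Q$-letters can be partitioned into pairwise non-crossing negligible pairs, and that the same holds for its $E$-letters. Then $g$ has no isolated letter. This applies in particular if $\pi_3(g)$ and $\pi_4(g)$ belong to $\bH_B$.
\end{lem}

\begin{proof}
Let $g'$ be the gap of a negligible pair. We first show that a cancellation pairing of $\pi_B(g')$ covers at least half of each block of $g'$. This is clear if $\pi_B(g')=1$. In the other case, only $a_e$-letters and $b_e$-letters survive. No pair lies within a single block, by (C2) and because blocks are reduced.

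Suppose that two surviving $a_e$-letters of one block have opposite exponents. As the underlying path is reduced, they are separated by an $\ell$-letter with $\ell\notin\st(a_e)$. This letter is paired, and by (C1) its partner also lies between the two surviving letters. This is a pair within a block, which is impossible. So the surviving $a_e$-letters of a block all have the same exponent. As the block is balanced, at most half of its $a_e$-letters survive. The same holds for $b_e$, which proves the assertion.

Form a matching of $g$ from the given pairs of $Q$-letters, together with a cancellation pairing of $\pi_B(g')$ for the gap $g'$ of each outermost such pair. Form a second matching in the same way from the $E$-letters. Suppose that $g$ has an isolated letter. Each of the given pairs spans an interval; let $J$ be a maximal union of overlapping intervals. Every isolated letter of $J$ is paired within $J$. Every block of $J$ lies in the gap of an outermost $Q$-pair or $E$-pair contained in $J$. So the pairs of the two matchings lying in $J$ cover at least half of $J$. This contradicts Lemma~\ref{lem:random}.
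\end{proof}

\subsection{Reading positions on the tracks}

In $A(\Gamma)$, replace the free group $F_2$ at each track vertex by a subgroup which is free of countably infinite rank. By the normal form theorem for graph products \cite{HM}, this gives a subgroup $\bG\leq A(\Gamma)$ which is again a RAAG. Its generators are the tests, the $z_i$, and elements $(\ell^{(i)},k)$ with $k\in\mathbb N$. We write $\bG_Z$ for its standard subgroup corresponding to $Z$. Define a homomorphism
\[f\colon\bH\to\bG,\qquad f(\ell,k)=t_\ell\prod_{i\,:\,\ell\in D_i}(\ell^{(i)},k),\]
where $t_\ell$ is omitted if there is no test over $\ell$. We also apply $f$ to words, letter by letter. For a set $I$ of tracks, $f_I$ denotes $f$ followed by the retraction onto these tracks. The map $f_{\{i\}}$ is a copy of $\pi_i$.

The \textbf{position} of a letter in a word is the element of $\bH_\Theta$ obtained by applying $\pi_\Theta$ to the prefix preceding this letter.

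\begin{lem}\label{lem:position}
\begin{enumerate}
\item Reducing a word by a cancellation pairing does not change the position of a surviving isolated letter, $a_e$-letter or $b_e$-letter.
\item Let $(i,j,\ell)$ be one of $(1,2,\qf)$, $(4,5,b_e)$ or $(6,7,a_e)$. Let $W$ be a reduced word in $\bH_{D_i}$ such that $f_{\{i,j\}}(W)$ lies in the subgroup generated by track $i$. Then $\pi_\Theta(W)=1$, and every $\ell$-letter of $W$ has position $1$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the letter lies in the gap of no pair of $\Theta$-letters, by (C1). Now apply (C2) to the prefix preceding it. In (2), take a cancellation pairing of $f_{\{i,j\}}(W)$. All letters on track $j$ are paired. All letters on track $i$ survive, since the retraction to that track is a reduced word. By (C1), no pair on track $j$ has a letter $(\ell^{(i)},k)^{\pm1}$ in its gap. So the letters on track $j$ preceding such a letter cancel among themselves.
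\end{proof}

\subsection{From relations to accepting paths}

The following lemma is the main step of the proof of Proposition~\ref{prop:construction}.

\begin{lem}\label{lem:descent}
If $f(w)\in\bG_Z$ for some non-empty admissible word $w$, then $\cP$ has a solution.
\end{lem}

\begin{proof}
Fix a cancellation pairing of $f(w)$. It pairs all the tests. So whenever $t_\ell$ exists, it partitions the $\ell$-letters of $w$ into pairs, which we call \textbf{test pairs}. The two letters of a test pair have opposite exponents, but their labels may differ. Let $g$ be the gap in $w$ of a test pair of $\ell$-letters.
\begin{itemize}
\item By (C2), $f(g)$ lies in the subgroup generated by the link of $t_\ell$. Table~\ref{tab:tests} therefore constrains all the retractions $f_I(g)$.
\item By (C1), if $\ell'\notin\lk(\ell)$ has a test, then the $\ell'$-letters of $g$ form test pairs among themselves.
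\item Since the path underlying $w$ is reduced, $g\notin\bH_{\st(\ell)}$.
\end{itemize}

For $\ell=a_e$ or $b_e$, Table~\ref{tab:tests} gives $\pi_3(g),\pi_4(g)\in\bH_B$. By Lemma~\ref{lem:cover}, the test pair then lies within one block. Hence \emph{all blocks of $w$ are balanced}.

For isolated $\ell$, the table shows that the reduced form of $\pi_3(g)$ has no $\Theta$-letter. So the two letters of the test pair have the same position in $w$, which we call the position of the pair.

\begin{claim}\label{claim:state}
Let $q\in Q$. The gap of a test pair of $q$-letters with position $\tau$ contains a letter with position $\tau$ in $w$, which is either a $q$-letter or an $e$-letter with $e^-=q$.
\end{claim}

\begin{proof}
Let $g$ be the gap. Then $\pi_4(g)\in\bH_{\{q\}}$, and $\pi_3(g)\in\bH_D$ with $D=\{e,v_e\mid e^-=q\}$. If both belonged to $\bH_B$, Lemma~\ref{lem:cover} would give $g=\pi_4(g)=1$, which is impossible. So an isolated letter survives in the reduction of one of them. No $\Theta$-letter does, and Lemma~\ref{lem:position}(1) concludes.
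\end{proof}

\begin{claim}\label{claim:transition}
Let $e\in E$. The gap of a test pair of $e$-letters with position $\tau$ contains either an $e$-letter with position $\tau$ in $w$, or an $e^+$-letter with position $\tau\nu$ in $w$, where $1\neq\nu\in\bH_{\{u_e\}}$.
\end{claim}

\begin{proof}
Let $g$ be the gap, and write $a,b,v,u,q$ for $a_e,b_e,v_e,u_e,e^+$. Table~\ref{tab:tests} gives
\[\pi_3(g)\in\bH_{\{e,v\}},\qquad\pi_4(g)\in\bH_{\{q,v,a,b,u\}},\qquad\pi_8(g)\in\bH_B.\]
Let $\Pi_3,\Pi_4,\Pi_8$ be cancellation pairings of these three words. Let $W$ be the reduced word formed by the letters surviving $\Pi_4$.

Suppose the claim fails. By Lemma~\ref{lem:position}(1), no $e$-letter survives $\Pi_3$, and all $q$-letters of $W$ have position $1$ in $W$. By Table~\ref{tab:tests}, the element $f_{\{4,5\}}(W)=f_{\{4,5\}}(g)$ lies in the subgroup generated by track $4$. So, by Lemma~\ref{lem:position}(2),
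\begin{equation}\label{eq:pinned}
\text{all $q$-letters and $b$-letters of $W$ have position $1$ in $W$.}
\end{equation}

\textbf{Step 1: Some test pair of $v$-letters in $g$ survives $\Pi_4$.} The word $g$ has an isolated letter. Otherwise $g=\pi_3(g)$ would be a non-empty word of $v$-letters. These would all have the same exponent, and could not form test pairs.

Every letter of $g$ other than a $v$-letter is covered by $\Pi_3$ or $\Pi_8$. In particular, $g$ has two mutually inverse isolated letters. By Lemma~\ref{lem:random}, more than half of the letters of $g$ are covered by none of $\Pi_3,\Pi_4,\Pi_8$. So more than half of its $v$-letters survive $\Pi_4$, and two of those form a test pair. Let $h$ be the gap of this pair.

\textbf{Step 2: Pairing the isolated letters of $h$.} By Table~\ref{tab:tests}, $\pi_3(h)\in\bH_{\st(v)}$. Since $h\notin\bH_{\st(v)}$, the word $h$ has an isolated letter. We will contradict this using Lemma~\ref{lem:cover}. A cancellation pairing of $\pi_3(h)$ partitions the $E$-letters of $h$ as required.

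By (C1) and Step~1, the $Q$-letters of $h$ covered by $\Pi_4$ are paired within $h$, and these pairs are negligible. The other $Q$-letters of $h$ are $q$-letters of $W$. Delete from $\pi_4(h)$ the pairs of $\Pi_4$ contained in $h$, and call the result $h_1$. By (C2), and because $D_6,D_7,D_8\subseteq D_4$, we have $f_{\{6,7,8\}}(h_1)=f_{\{6,7,8\}}(h)$ in $\bG$. By Table~\ref{tab:tests}, the reduced form of this element has no letter over $q$. A cancellation pairing of the word $f_{\{6,7,8\}}(h_1)$ therefore partitions the remaining $q$-letters into non-crossing pairs of mutually inverse letters. These cross no pair of $\Pi_4$, since by (C1) a surviving isolated letter lies in no gap of $\Pi_4$.

\textbf{Step 3: The new pairs are negligible.} Consider one of them, with gap $g'$ in $h$ and gap $W'$ in $W$. As its letters lie in no gap of $\Pi_4$, its gap in $h_1$ is also $W'$, and $\pi_4(g')=W'$ in $\bH$. Within tracks $6,7,8$, the link of a generator $(q^{(8)},k)$ is exactly track $6$. So, by (C2),
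\begin{equation}\label{eq:six}
\text{$f_{\{6,7,8\}}(W')$ lies in the subgroup generated by track $6$.}
\end{equation}
In particular $\pi_8(W')=1$, and hence $\pi_{\{v\}}(W')=1$. Since $v$ commutes with $a,b,u$, it follows that $\pi_B(g')=\pi_B(W')=\pi_6(W')$ in $\bH$.

Let $W''$ be obtained by reducing the word $\pi_6(W')$. It consists of $a$-letters, $b$-letters and $u$-letters. By \eqref{eq:six} and Lemma~\ref{lem:position}(2), we have $\pi_\Theta(W'')=1$ and all $a$-letters of $W''$ have position $1$. By \eqref{eq:pinned} and Lemma~\ref{lem:position}(1), all its $b$-letters have position $1$ too. So a maximal subword of $u$-letters in $W''$ would represent the identity. As $W''$ is reduced, it has no $u$-letter, and $\pi_B(g')\in\bH_{\{a,b\}}$.

The blocks of $g'$ are blocks of $w$, so they are balanced. The pair is thus negligible. Lemma~\ref{lem:cover} now applies to $h$ and gives the contradiction.
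\end{proof}

We can now finish the proof of the lemma. Since $f(w)\in\bG_Z$, we have $\pi_3(w)=1$ and $\pi_4(w)\in\bH_{\{\qi\}}$. If $\pi_4(w)$ were trivial, Lemma~\ref{lem:cover} would give $w=\pi_3(w)=1$. So $w$ has a $\qi$-letter with position $1$, by Lemma~\ref{lem:position}(1).

Starting from this letter, apply Claims~\ref{claim:state} and~\ref{claim:transition} repeatedly, each time to the test pair of the letter just found. Each new test pair lies inside the previous gap. So the process stops, which can only happen at a $\qf$-letter. Along the way we have followed an accepting path $e_1,\dots,e_N$, and the last letter has position $\nu_1\cdots\nu_N$ with $1\neq\nu_i\in\bH_{\{u_{e_i}\}}$. On the other hand, $f_{\{1,2\}}(w)$ lies in the subgroup generated by track $1$, so this position is $1$ by Lemma~\ref{lem:position}(2). By Lemma~\ref{lem:post}(2), the instance $\cP$ has a solution.
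\end{proof}

The last step is a normal form argument, similar to the use of HNN extensions in \cite[Section~6]{AGH}.

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
Let $X$ be the atomless probability space used in Lemma~\ref{lem:random}, where $xh$ is the translate of $x$ by $h^{-1}$. For $h\in A(\Delta_0)$, let $\lambda(x,h)\in\bH$ be the element spelled by a path from $1$ to $h$. It does not depend on the path, because labels are constant on hyperplanes. So $\lambda$ is a cocycle. Let the $z_i$ act trivially on $X$, and set
\[c(x,\ell)=f(\lambda(x,\ell))\quad(\ell\in V),\qquad c(x,z_i)=z_i.\]
Since $K_\ell$ commutes with $z_{\alpha_\ell}$ and $z_{\beta_\ell}$, this defines a cocycle $X\times A(\Delta)\to\bG\leq A(\Gamma)$.

Let $\rho$ be the retraction of $\bG$ onto the subgroup generated by track $1$ and $\Sigma\setminus\{z_0\}$. Then $\rho\circ c(x,\cdot)$ sends a reduced word not involving $z_0$ to a labelled copy of itself, which is again reduced. In particular, if such a word is non-empty, its image under $c$ is non-trivial.

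Suppose that $c(x,w)=1$ for a non-empty reduced word $w$ in $A(\Delta)$. Then $w$ involves $z_0$. Take an innermost pair of $z_0$-letters in a cancellation pairing of its image. This gives a subword $z_0^{\pm1}w'z_0^{\mp1}$ of $w$, where $w'$ does not involve $z_0$ and has image in $A(S)*\bG_Z$, with $S$ the link of $z_0$ in $\Sigma$. Applying $\rho$ shows that all letters of $w'$ belong to $S\cup V$. At least one belongs to $V$, because $w$ is reduced.

No vertex of $S$ is adjacent to $\Gamma_0$. So the images of the maximal $S$-subwords and maximal $V$-subwords of $w'$, which are non-trivial, form a normal form in $A(S)*A(\Gamma_0)$. Hence every maximal $V$-subword has image in $\bG_Z$. By Lemma~\ref{lem:descent}, the instance $\cP$ has a solution, contrary to our assumption.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The graph $\Gamma$ is connected and has diameter at least $3$, so it is not a join. Its extension graph thus has infinite diameter \cite[Lemma~3.5]{KK}, and contains $\Gamma\sqcup\Gamma$ as an induced subgraph. Finite induced subgraphs of $\Gamma^{\mathrm{ext}}$ define subgroups of $A(\Gamma)$ by \cite[Theorem~1.3]{KK}, so
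\begin{equation}\label{eq:double}
A(\Gamma)*A(\Gamma)\ \text{ embeds as a subgroup in }\ A(\Gamma).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graphs of Section~\ref{sec:graphs} are computable from $\cP$, and have clique number $22$ by Lemma~\ref{lem:cliques}. The implication (1)$\Rightarrow$(3) is Proposition~\ref{prop:obstruction}.

For (3)$\Rightarrow$(2), take the cocycle of Proposition~\ref{prop:construction}. Compose it with an embedding of $A(\Gamma)$ onto a subgroup of infinite index of itself, which exists by \eqref{eq:double}. Then apply Lemma~\ref{lem:cocycles}(3).

For (2)$\Rightarrow$(1), write both actions on the right. The equation $xh=x\,c(x,h)$ defines a cocycle with trivial kernel, and Lemma~\ref{lem:cocycles}(2) applies.

Finally, an enumeration of the pairs of graphs satisfying (1), or of those satisfying (2), would give an enumeration of the instances of Post's problem without a solution. No such enumeration exists.
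\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mutual}]
Consider the graphs $\Gamma$ and $\Gamma\sqcup\Delta$. The group $A(\Gamma)$ is a subgroup of $A(\Gamma\sqcup\Delta)$, so it measurably embeds into it. If $\cP$ has a solution, there is no measurable embedding in the other direction, since it would restrict to one of $A(\Delta)$.

If $\cP$ has no solution, extend the cocycle of Proposition~\ref{prop:construction} to $A(\Gamma)*A(\Delta)$, with values in $A(\Gamma)*A(\Gamma)$, by letting the first factor act trivially and map identically. By the normal form for free products, the extension has trivial kernel. We conclude with \eqref{eq:double} and Lemma~\ref{lem:cocycles}(2).
\end{proof}

We have not tried to optimise the dimension, and in our construction both graphs depend on $\cP$. This leaves the following open.

\begin{question}
What is the smallest dimension in which measurable embeddability between RAAGs is undecidable? Is it undecidable for a single, fixed target $A(\Gamma)$?
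\end{question}

\end{document}
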